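\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Sb}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Sym}{{\rm Sym}}

\title[Anomalous scaling in the Kazantsev--Kraichnan model]{Anomalous scaling and heavy tails of the magnetic field in the Kazantsev--Kraichnan model}
\author{Claude}
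\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a magnetic field of nonzero mean on the torus of dimension $d\geq 3$, transported and stretched by a Gaussian velocity which is white in time and has spectrum $|k|^{-d-\xi}$. For small $\xi$ we construct the stationary field at zero resistivity. We show that its moments are finite up to order $c/\xi$ and infinite from order $C/\xi$ on. For every $n$ and all sufficiently small $\xi$, we then prove that the $n$--point function obeys anomalous power laws at short distances, with nonzero amplitudes. The isotropic and anisotropic exponents are those which Adzhemyan, Antonov, Lanotte and Mazzino predicted by the renormalization group, with an error $O(\xi^2)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It has been known since the work of Kazantsev \cite{Kazantsev} that the correlations of a magnetic field obey closed linear equations when the conducting fluid has a Gaussian velocity which is white in time. In this model, named after Kazantsev and Kraichnan \cite{Kraichnan}, the divergence free field $B$ solves the induction equation
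\begin{equation}\label{eq:induction}
dB+\sqrt2\,\bigl(\circ\, dW\cdot\nabla B-B\cdot\nabla\circ dW\bigr)=\kappa\triangle B\,dt .
\end{equation}
Here $\kappa$ is the resistivity and $W$ is a Wiener process with spatial covariance
\begin{equation}\label{eq:spectrum}
Q(x)=c_\xi\sum_{k\in\Z^d\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^{d+\xi}}\,P_k,\qquad P_k=I-\frac{k\otimes k}{|k|^2}.
\end{equation}
The exponent $\xi\in(0,2)$ measures the regularity of the velocity, and the constant $c_\xi$ only fixes the unit of time. The spatial mean $B^o\neq0$ of the field is conserved, and it feeds the fluctuations. By linearity we may assume $|B^o|=1$.

In the self--similar range of scales, the equation for the pair correlation can be solved. When $d=3$ there is no dynamo effect for $\xi<1$, and the stationary pair correlation diverges at short distances like $r^\gamma$, where (cf. \cite{Vergassola} \cite{LanotteM})
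\[
\gamma=-\frac{3+\xi}{2}+\frac32\sqrt{1-\frac{\xi(\xi+2)}3}=-\xi+O(\xi^2).
\]
No such solution is available for three or more points. By the field theoretic renormalization group, Adzhemyan and Antonov \cite{AdzhemyanA} and Antonov, Lanotte and Mazzino \cite{AntonovLM} predicted that the part of $B^{\otimes n}$ which transforms like the spherical harmonics of degree $m$ has the scaling dimension
\begin{equation}\label{eq:exponents}
\gamma_{n,m}=-\frac{n(n+d)}{2(d+2)}\,\xi+\frac{(d+1)\,m(m+d-2)}{2(d-1)(d+2)}\,\xi+O(\xi^2).
\end{equation}
The nonlinear dependence on $n$ is what is meant by anomalous scaling. The derivation is formal, and it presupposes that the higher correlation functions exist at zero resistivity. This is not evident: the stretching term multiplies $B$ by $\nabla W$, which is only a distribution, and \eqref{eq:induction} has neither a conserved energy nor a maximum principle.

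In this paper we determine, up to constants, how many moments exist when $\xi$ is small, and we prove \eqref{eq:exponents}. We work in any dimension $d\geq3$.

We first smooth the velocity below a viscous scale $\eta$ with $\eta^\xi\leq\kappa$. This is the regime of bounded magnetic Prandtl number. We start the field from $B^o$ in the remote past and let $\kappa,\eta\to0$. For small $\xi$, the solution converges to a random distribution $B$, the stationary field at zero resistivity (cf. Theorem \ref{th:stationary}). There are constants $c_0,C_0>0$, depending only on $d$, such that
\begin{equation}\label{eq:threshold}
\E\|B\|_{H^{-d}}^p<\infty\quad\text{if}\quad p\leq \frac{c_0}{\xi},\qquad\qquad
\E\|B\|_{H^{-d}}^p=\infty\quad\text{if}\quad p\geq \frac{C_0}{\xi}.
\end{equation}
The divergence already occurs in a single Fourier coefficient (cf. Theorem \ref{th:heavy}). Thus the stationary field has heavy tails however far $\xi$ lies below the dynamo threshold. A passive scalar, which obeys the maximum principle, has no such instability.

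We then fix $n\geq2$ and take $\xi\leq\xi_0(n,d)$. By \eqref{eq:threshold}, a restriction of this kind cannot be avoided. Let $B_r$ be the average of $B$ against a radial mollifier at scale $r$. Let $H$ be a homogeneous harmonic polynomial of degree $m\leq n$, with $n-m$ even. We prove (cf. Theorem \ref{th:scaling}) that as $r\to0$,
\begin{equation}\label{eq:main}
\E\Bigl(|B_r|^{n-m}H(B_r)\Bigr)=a\,r^{\gamma_{n,m}}+O(r^{1/2}),\qquad a=H(B^o)+O(\xi).
\end{equation}
The exponent $\gamma_{n,m}$ depends only on $n,m,d,\xi$ and satisfies \eqref{eq:exponents}. This follows from a short distance expansion of the whole $n$--point function (cf. Theorem \ref{th:expansion}). It also yields the persistence of anisotropy at small scales which was predicted in \cite{AntonovLM} (cf. Remark \ref{re:skewness}).

The proofs use the action of the generator of \eqref{eq:induction} on polynomials of degree $n$ in the field. This action is a degenerate elliptic system in $nd$ variables. As $\xi\to0$, its transport part tends to the Laplacian, though not uniformly near the collisions $x_i=x_j$. Its stretching part consists of about $n^2$ terms of size $\xi$, with singularities of critical order. A Hardy inequality, weighted by the distance to the nearest neighbor, shows that their total strength is at most $Cn\xi$. This gives the first half of \eqref{eq:threshold}. For the second half, the noise can imitate a fixed dynamo at a cost $C/\xi$ per unit time. To obtain \eqref{eq:main}, we construct homogeneous solutions of the self--similar system, the zero modes, and show that they govern the $n$--point function at short distances.

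We close with the earlier work. Formula \eqref{eq:exponents} has been continued formally to second order (cf. e.g. \cite{AntonovG}); we do not identify that coefficient here. For smooth velocities, dynamo action and intermittency were studied by Baxendale and Rozovskii \cite{BaxendaleR}. It is known in physics that moments of different orders may become unstable at different parameter values (cf. e.g. \cite{SeshasayananP}). For rough velocities, the closest mathematical result is due to Bagnara, Grotto and Maurelli \cite{BagnaraGM}. They prove well--posedness and anomalous regularization at zero resistivity in $\R^d$, in the whole range $\xi<1$ when $d=3$. Their estimates concern second moments. To our knowledge, neither the existence of the higher stationary correlations nor their scaling had been proved. For the passive scalar, the role of zero modes was discovered in \cite{GawedzkiK} \cite{ChertkovFKL}, and our first order computation is modeled on the formal perturbation theory of \cite{GawedzkiK} \cite{BernardGK}. The degenerate operators of the scalar problem were analyzed by Eyink and Xin \cite{EyinkX} and by Hakulinen \cite{Hakulinen}. For recent work on the higher moments of passive scalars, see \cite{ScalarA} \cite{ScalarB}. We also borrow three tools: decompositions of a covariance into kernels of finite range (cf. e.g. \cite{BrydgesGM}), the averaging of a flow over random translations \cite{DittrichMSR} \cite{GilbertB} \cite{Rowan}, and the compactness method of Avellaneda and Lin \cite{AvellanedaL}.

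\section{Notation and Preliminaries}

\subsection{Notation}

We assume throughout that $d\geq3$ and $0<\xi\leq1/2$, and we fix a unit vector $B^o\in\R^d$. The torus $\T=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure, and for $x\in\T$ we write $|x|$ for the distance to the origin. The norm of $L^2(\T^n)$ is $\|\cdot\|$. Up to the end of Section \ref{sec:heavy}, the positive constants $c,C$ depend only on $d$, and $C_n$ depends only on $d$ and $n$. No such constant depends on $\xi$, $\kappa$ or $\eta$. Repeated space indices $a,b,a',b'\in\{1,\dots,d\}$ are summed.

For $x=(x_1,\dots,x_n)$ in $\T^n$ or in $(\R^d)^n$, we set
\[
x_{ij}=x_i-x_j,\qquad \delta_i=\min\bigl(\{1\}\cup\{|x_{ij}|:j\neq i\}\bigr),\qquad \delta=\min_i\delta_i .
\]
The gradient in $x_i$ is $\nabla_i=(\partial_{i,a})_a$. Let $E_n=(\R^d)^{\otimes n}$, with its Euclidean inner product $\langle\cdot,\cdot\rangle$. Let $S_i^{ab}$ be the operator on $E_n$ which acts on the $i$--th factor by $v\mapsto v^be_a$. It has norm one.

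A function $F(x_1,\dots,x_n)$ with values in $E_n$ is \emph{symmetric} if it is unchanged when the points and the tensor factors are permuted in the same way. A function on $\T^n$ is \emph{centered} if $\pi_iF=0$ for every $i$, where $\pi_i$ is the average in $x_i$.

By a \emph{kernel} we mean an even function $K$ with values in the symmetric $d\times d$ matrices, smooth away from the origin, such that $\partial_aK^{ab}=0$. We set
\begin{align}
\Gamma_K(F,G)&=\sum_{i,j}K^{ab}(x_{ij})\,\langle\partial_{i,a}F,\partial_{j,b}G\rangle,\label{eq:Gamma}\\
\Sigma_KF&=\sum_{i\neq j}\Bigl(2\,\partial_{a'}K^{ab}(x_{ij})\,S_i^{aa'}\partial_{j,b}F+\partial_{a'}\partial_{b'}K^{ab}(x_{ij})\,S_i^{aa'}S_j^{bb'}F\Bigr).\label{eq:Sigma}
\end{align}
The first expression describes transport and the second one stretching.

\subsection{Preliminaries}

For each $d$, fix once and for all a nonzero real radial function $\varphi\in C_c^\infty(\{|x|<1/2\})$. Set $q=(\nabla^2-I\triangle)(\varphi*\varphi)$, and normalize $\varphi$ so that $q(0)=I$. Then $q$ is a smooth isotropic kernel supported in $\{|x|<1\}$. Its Fourier transform is $\varpi(|k|)P_k$, where $\varpi(|k|)=|k|^2\widehat\varphi(k)^2\geq0$. For $\ell>0$ and $0\leq\eta\leq1$, define
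\[
q_\ell(x)=\sum_{y\in2\pi\Z^d}q\Bigl(\frac{x+y}\ell\Bigr),\qquad Q_\eta=\xi\int_\eta^\infty q_\ell\;\ell^{\xi-1}d\ell .
\]
By the Poisson summation formula,
\begin{equation}\label{eq:poisson}
q_\ell(x)=\frac{\ell^d}{(2\pi)^d}\sum_{k\neq0}\varpi(\ell|k|)P_ke^{ik\cdot x},\qquad
Q_\eta(x)=c_\xi\sum_{k\neq0}\chi(\eta|k|)\frac{e^{ik\cdot x}}{|k|^{d+\xi}}P_k,
\end{equation}
where
\[
c_\xi\,\chi(t)=\frac{\xi}{(2\pi)^d}\int_t^\infty\varpi(s)s^{d+\xi-1}ds,\qquad\chi(0)=1 .
\]
Thus $Q_0$ is the covariance \eqref{eq:spectrum}, with $c\,\xi\leq c_\xi\leq C\xi$, and $\chi$ is a nonincreasing, rapidly decaying cutoff.

\begin{lemma}\label{le:Q} The following hold for $0\leq\eta\leq1$.
\begin{enumerate}
\item[(i)] We have $Q_\eta(0)=\nu_\eta I$, with $1\leq\nu_0\leq C$ and $\nu_0-\nu_\eta=\eta^\xi$. The kernel $Q_0-Q_\eta$ is of positive type and vanishes for $|x|\geq\eta$.
\item[(ii)] We have $|\nabla Q_\eta(x)|\leq C\xi|x|^{\xi-1}$ and $|\nabla^2Q_\eta(x)|\leq C\xi|x|^{\xi-2}$.
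\item[(iii)] For $|x|\leq2$ we have $Q_0(x)=\nu_0I-D(x)+\xi R(x)$. Here $R$ is a smooth kernel with $R(0)=0$, each of whose derivatives is bounded uniformly in $\xi$, and
\begin{align}
D(x)&=\xi\int_0^\infty\bigl(I-q(x/\ell)\bigr)\ell^{\xi-1}d\ell=c_\xi\int_{\R^d}\frac{1-\cos k\cdot x}{|k|^{d+\xi}}P_k\,dk\label{eq:D1}\\
&=\beta_\xi|x|^\xi\Bigl(I+\frac{\xi}{d-1}P_x\Bigr),\qquad\qquad\beta_\xi=1+O(\xi).\label{eq:D2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell\leq1$ and $x\in[-\pi,\pi]^d$ we have $q_\ell(x)=q(x/\ell)$, which vanishes unless $\ell>|x|$. For $\ell\geq1$, each $C^l$ norm of $q_\ell$ is $O(\ell^{-2})$ by \eqref{eq:poisson}. The matrix $q_\ell(0)$ is a nonnegative multiple of $I$, by the symmetries of $\Z^d$. Integrating in $\ell$, we obtain (i) and (ii).

Define $D$ by the first integral in \eqref{eq:D1}. The decomposition in (iii) holds with
\[
R(x)=\int_1^\infty\bigl(q_\ell(x)-q_\ell(0)+I-q(x/\ell)\bigr)\ell^{\xi-1}d\ell .
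\]
Since $q$ is even, the expression in parentheses is $O(\ell^{-2})$ in each $C^l(\{|x|\leq2\})$. The second formula in \eqref{eq:D1} follows from Fourier inversion. The kernel $D$ is isotropic and homogeneous of degree $\xi$, so $D(x)=|x|^\xi(\beta_\xi I+\beta'P_x)$. The condition $\partial_aD^{ab}=0$ reads $(d-1)\beta'=\xi\beta_\xi$. Finally,
\[
\beta_\xi=D^{11}(e_1)=1+\xi\int_1^\infty\bigl(1-q^{11}(e_1/\ell)\bigr)\ell^{\xi-1}d\ell=1+O(\xi).\qedhere
\]
\end{proof}

We realize all the smoothed velocities $W^\eta$, $0<\eta\leq1$, on one probability space $\Omega$. They are two--sided Wiener processes whose joint covariance per unit time is $Q_{\max(\eta,\eta')}(x-y)$. For this, it suffices to attach a Brownian sheet to each real Fourier mode and to evaluate it at $(t,\chi(\eta|k|))$. For fixed $\eta$ we can write $W^\eta=\sum_l\sigma_lw^l$, where the $w^l$ are independent Brownian motions. The $\sigma_l$ come in pairs, proportional to $e\cos k\cdot x$ and $e\sin k\cdot x$ with $e\perp k$.

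Set $L_vB=v\cdot\nabla B-B\cdot\nabla v$. Summing over each pair gives $\sum_lL_{\sigma_l}^2=\nu_\eta\triangle$. Hence the It\^o form of \eqref{eq:induction}, with the velocity $W^\eta$, is
\begin{equation}\label{eq:ito}
dB=(\kappa+\nu_\eta)\triangle B\,dt-\sqrt2\sum_lL_{\sigma_l}B\,dw^l .
\end{equation}

\begin{definition}\label{de:admissible}
We call $\varepsilon=(\kappa,\eta)$ admissible if $0<\eta^\xi\leq\kappa\leq1$. For such $\varepsilon$, we denote by $B^\varepsilon_s(t)$, $t\geq s$, the solution of \eqref{eq:ito} which equals $B^o$ at time $s$.
\end{definition}

We use the following standard facts about \eqref{eq:ito}, whose coefficients are smooth (cf. \cite{Kunita}, Chapters 4 and 6). The solution exists, is unique and is smooth in $x$. Each of its $C^l$ norms has finite moments of all orders, locally uniformly in time. Indeed, it is the average over the molecular noise of the push--forward of $B^o$ by a stochastic flow of smooth diffeomorphisms. The solution is divergence free, its spatial mean is $B^o$, and its law is invariant under translations. Its expectation solves the heat equation, and so it equals $B^o$.

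Given $0\leq\eta\leq1$ and $\kappa_1,\dots,\kappa_n\geq\eta^\xi$, we define, for $F,G:\T^n\to E_n$,
\begin{align*}
\cE_{\kappa,\eta}(F,G)&=\int_{\T^n}\Bigl(\sum_i\kappa_i\langle\nabla_iF,\nabla_iG\rangle+\Gamma_{Q_\eta}(F,G)\Bigr),\\
\fa_{\kappa,\eta}(F,G)&=\cE_{\kappa,\eta}(F,G)+\int_{\T^n}\langle\Sigma_{Q_\eta}F,G\rangle .
\end{align*}
We abbreviate $\cE_{\kappa,\eta}(F,F)$ as $\cE_{\kappa,\eta}(F)$. When $\eta$ and all the $\kappa_i$ vanish, we write $\cE$ and $\fa$.

\begin{lemma}\label{le:hopf}
Let $B^1,\dots,B^n$ be solutions of \eqref{eq:ito}, with the regularity and the moments stated above, for admissible parameters $(\kappa^i,\eta^i)$. Suppose that $n=2$ or that the parameters do not depend on $i$. Set $\eta=\max_i\eta^i$ and $\kappa_i=\kappa^i+\eta^\xi-(\eta^i)^\xi\geq\eta^\xi$. Then $F(t,x)=\E\bigl(B^1(t,x_1)\otimes\cdots\otimes B^n(t,x_n)\bigr)$ satisfies
\begin{equation}\label{eq:hopf}
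\int_{\T^n}\langle\partial_tF,G\rangle=-\fa_{\kappa,\eta}(F,G)\qquad\text{for all smooth } G.
\end{equation}
\end{lemma}

\begin{proof}
On the $i$--th factor, $L_\sigma$ acts as $\sigma^a(x_i)\partial_{i,a}-\partial_{a'}\sigma^a(x_i)S_i^{aa'}$. The noises acting on two different factors have the covariance $Q_\eta(x_{ij})$, and $\kappa^i+\nu_{\eta^i}=\kappa_i+\nu_\eta$. It\^o's formula therefore gives
\[
\partial_tF=\sum_i(\kappa_i+\nu_\eta)\triangle_iF+\sum_{i\neq j}Q_\eta^{ab}(x_{ij})\partial_{i,a}\partial_{j,b}F-\Sigma_{Q_\eta}F .
\]
We integrate by parts, using $\partial_aQ_\eta^{ab}=0$ and $Q_\eta(0)=\nu_\eta I$.
\end{proof}

\section{Coercivity and the limit of zero resistivity}\label{sec:coercive}

\subsection{Degenerate ellipticity; a weighted Hardy inequality}
In this subsection $0\leq\eta\leq1$ and $\kappa_i\geq\eta^\xi$ for all $i$. We keep track of the dependence on $n$.

\begin{lemma}\label{le:elliptic} The following hold for $x\in\T^n$ and $z\in(\R^d)^n$.
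\begin{enumerate}
\item[(i)] $\sum_i\kappa_i|z_i|^2+\sum_{i,j}Q_\eta(x_{ij})z_i\cdot z_j\geq\sum_i\delta_i^\xi|z_i|^2$.
\item[(ii)] $0\leq\sum_{i,j}(Q_0-Q_\eta)(x_{ij})z_i\cdot z_j\leq n\eta^\xi|z|^2$. In particular, $\cE(F)\leq n\,\cE_{\kappa,\eta}(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For each $\ell$ the block matrix $\bigl(q_\ell(x_{ij})\bigr)_{i,j}$ is nonnegative. If $\ell\leq\delta_i$, its $i$--th diagonal block is $I$ and the other blocks of the $i$--th row and column vanish. Hence
\[
\sum_{i,j}q_\ell(x_{ij})z_i\cdot z_j\geq\sum_{i:\ \ell\leq\delta_i}|z_i|^2 .
\]
Integration against $\xi\ell^{\xi-1}d\ell$ over $(\eta,\infty)$ gives the lower bound $\sum_i(\delta_i^\xi-\eta^\xi)_+|z_i|^2$. We add $\sum_i\kappa_i|z_i|^2$.

(ii) This block matrix is nonnegative and its diagonal blocks equal $\eta^\xi I$. Hence all its blocks have norm at most $\eta^\xi$.
\end{proof}

The stretching terms will be controlled by the weights
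\[
w_j=\delta_j^{-\xi}\sum_{i\neq j}|x_{ij}|^{2\xi-2}\;\geq\;\sum_{i\neq j}|x_{ij}|^{\xi-2}.
\]

\begin{lemma}\label{le:hardy} There is $c>0$ such that if $n\xi\leq c$, the following hold for every $j$ and every smooth $F$.
\begin{enumerate}
\item[(i)] $\displaystyle\int w_j|F|^2\leq Cn\int\bigl(\delta_j^\xi|\nabla_jF|^2+|F|^2\bigr)$.
\item[(ii)] $\displaystyle\int|F-\pi_jF|^2\leq C\int\delta_j^\xi|\nabla_jF|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We freeze the variables other than $x_j$, and integrate over $x_j\in\T$ only. Set $h=1+\sum_{i\neq j}|x_{ij}|^{-2}$, so that $\delta_j^2h\geq1$ and $\int h\leq Cn$. We may assume $n\xi\leq1$, so that $n^\xi\leq e$.

(i) H\"older's inequality for sums gives
\[
w_j=\delta_j^{\xi-2}\sum_{i\neq j}\bigl(\delta_j^2|x_{ij}|^{-2}\bigr)^{1-\xi}\leq\delta_j^{\xi-2}n^\xi(\delta_j^2h)^{1-\xi}\leq e\,\delta_j^\xi h .
\]
Set $g=\delta_j^{\xi/2}F$. Since $\delta_j$ is $1$--Lipschitz in $x_j$,
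\[
|\nabla_jg|^2\leq2\delta_j^\xi|\nabla_jF|^2+\xi^2h|g|^2,
\]
and in particular $g\in H^1(\T)$. As $d\geq3$, we can apply the classical Hardy inequality around each $x_i$. Summing over $i$, we find
\[
\int h|g|^2\leq Cn\int\bigl(|\nabla_jg|^2+|g|^2\bigr)\leq Cn\int\bigl(\delta_j^\xi|\nabla_jF|^2+|F|^2\bigr)+Cn\xi^2\int h|g|^2 .
\]
The last term is absorbed when $n\xi$ is small.

(ii) By the Sobolev--Poincar\'e inequality and H\"older's inequality,
\[
\|F-\pi_jF\|_{L^2}\leq C\|\nabla_jF\|_{L^{2d/(d+2)}}\leq C\|\delta_j^{\xi/2}\nabla_jF\|_{L^2}\,\|\delta_j^{-\xi/2}\|_{L^d}.
\]
We may assume $\xi d\leq4$. Then Jensen's inequality gives $\int\delta_j^{-\xi d/2}\leq\int h^{\xi d/4}\leq(Cn)^{\xi d/4}\leq C$.
\end{proof}

\begin{proposition}\label{pr:coercive} There is $c_1=c_1(d)\in(0,1)$ such that if $n\xi\leq c_1$, the following hold for smooth $F,G$.
\begin{enumerate}
\item[(i)] We have
\[
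\int|\Sigma_{Q_\eta}F|\,|G|\leq Cn\xi\,\bigl(\cE_{\kappa,\eta}(F)+n\|F\|^2\bigr)^{1/2}\bigl(\cE_{\kappa,\eta}(G)+n\|G\|^2\bigr)^{1/2}.
\]
\item[(ii)] If $F$ is centered, then $n\|F\|^2\leq C\cE_{\kappa,\eta}(F)$ and $\fa_{\kappa,\eta}(F,F)\geq\frac12\cE_{\kappa,\eta}(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{le:Q} (ii) and the Cauchy--Schwarz inequality in $i$,
\[
|\Sigma_{Q_\eta}F|\leq C\xi\sum_j\Bigl((nw_j)^{1/2}\delta_j^{\xi/2}|\nabla_jF|+w_j|F|\Bigr).
\]
Lemmas \ref{le:elliptic} (i) and \ref{le:hardy} (i) give
\begin{equation}\label{eq:two}
\sum_j\int\delta_j^\xi|\nabla_jF|^2\leq\cE_{\kappa,\eta}(F),\qquad\sum_j\int w_j|F|^2\leq Cn\bigl(\cE_{\kappa,\eta}(F)+n\|F\|^2\bigr).
\end{equation}
Another use of the Cauchy--Schwarz inequality proves (i). The first claim in (ii) is Lemma \ref{le:hardy} (ii), summed over $j$. Together with (i), it shows that $\fa_{\kappa,\eta}(F,F)\geq(1-Cn\xi)\cE_{\kappa,\eta}(F)$.
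\end{proof}

\begin{definition}\label{de:Hn}
We denote by $\cH_n$ the completion of $C^\infty(\T^n;E_n)$ for the norm $\bigl(\|F\|^2+\cE(F)\bigr)^{1/2}$.
\end{definition}

Since $\delta^{-\xi}$ is integrable, \eqref{eq:two} shows that $\cH_n$ is a space of functions, with $H^1\subset\cH_n\subset W^{1,1}$. A function in $\cH_l$, with $l<n$, has the same norm when it is viewed as a function of $n$ points. When $n\xi\leq c_1$ and $\kappa=\eta=0$, Lemma \ref{le:hardy} and Proposition \ref{pr:coercive} extend to $\cH_n$ by density. In particular, $\fa$ is then continuous on $\cH_n$.

\subsection{The stationary field}

\begin{theorem}\label{th:stationary}
Set $c_0=c_1/2$ and suppose $\xi\leq c_0/2$. There is a random divergence free distribution $B\in H^{-d}(\T)$, with spatial mean $B^o$ and a translation invariant law, such that the following hold.
\begin{enumerate}
\item[(i)] If $2\leq p\leq c_0/\xi$, then $B_s^\varepsilon(0)\to B$ in $L^p(\Omega;H^{-d})$ as $s\to-\infty$ and as $\varepsilon\to0$ through admissible values. In particular, $\E\|B\|^p_{H^{-d}}<\infty$.
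\item[(ii)] If $n\leq c_0/\xi$, then $F_n=\E(B^{\otimes n})$ belongs to $\cH_n$ and $\fa(F_n,G)=0$ for all $G\in\cH_n$.
\item[(iii)] For such $n$ we have $\|F_n-(B^o)^{\otimes n}\|_{\cH_n}\leq C_n\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) \emph{Uniform bounds.} Let $n\xi\leq c_1$. Set $F(t)=\E\bigl(B_0^\varepsilon(t)^{\otimes n}\bigr)$ and $G_l(t)=\E\bigl((B_0^\varepsilon(t)-B^o)^{\otimes l}\bigr)$. Each $G_l$ is centered, $G_1=0$ and $G_l(0)=0$. Expanding the product, we obtain
\begin{equation}\label{eq:split}
F=(B^o)^{\otimes n}+G_n+G_n' .
\end{equation}
Here $G_n'$ is a sum of terms $G_l\otimes(B^o)^{\otimes(n-l)}$ with $1\leq l<n$, up to permutations of the points and of the factors. Each term of $F-G_n$ is independent of at least one variable, so it is orthogonal to centered functions. We test \eqref{eq:hopf} with $G_n$:
\[
\frac12\frac d{dt}\|G_n\|^2=-\fa_{\kappa,\eta}(G_n,G_n)-\fa_{\kappa,\eta}(F-G_n,G_n).
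\]
Proposition \ref{pr:coercive} and Young's inequality give
\[
\frac d{dt}\|G_n\|^2+\frac12\cE_{\kappa,\eta}(G_n)\leq C_n\Bigl(1+\sum_{l<n}\cE_{\kappa,\eta}(G_l)\Bigr),\qquad\|G_n\|^2\leq C\cE_{\kappa,\eta}(G_n).
\]
By Gronwall's lemma and induction on $n$,
\begin{equation}\label{eq:apriori}
\sup_{t\geq0}\Bigl(\|F(t)\|^2+\|G_n(t)\|^2+\int_t^{t+1}\bigl(\cE_{\kappa,\eta}(F)+\cE_{\kappa,\eta}(G_n)\bigr)\Bigr)\leq C_n .
\end{equation}
The same argument applies, with the parameters of Lemma \ref{le:hopf}, to the mixed correlation $\E\bigl(B_0^\varepsilon(t)\otimes B_0^{\varepsilon'}(t)\bigr)$. This function is the sum of $B^o\otimes B^o$ and a centered function.

The operator $(1-\triangle)^{-d}$ has a bounded integral kernel. Hence, for a smooth random field $U$ and even $n$,
\begin{equation}\label{eq:negative}
\E\|U\|^n_{H^{-d}}\leq C_n\|\E(U^{\otimes n})\| .
\end{equation}
Let $n_*$ be the smallest even integer larger than $c_0/\xi$. Since $c_0/\xi\geq2$, we have $n_*\xi\leq c_1$. By \eqref{eq:apriori} and \eqref{eq:negative}, the fields $B_s^\varepsilon(0)$ are bounded in $L^{n_*}(\Omega;H^{-d})$. It is therefore enough to prove (i) for $p=2$.

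(b) \emph{The limit $s\to-\infty$.} Let $s'<s<0$. For $t\geq s$ the field $U=B^\varepsilon_{s'}-B^\varepsilon_s$ solves \eqref{eq:ito} and has zero spatial mean. Thus $\E(U\otimes U)$ is a centered solution of \eqref{eq:hopf}, whose value at time $s$ is $G_2(s-s')$. Proposition \ref{pr:coercive} (ii), \eqref{eq:apriori} and \eqref{eq:negative} give
\[
\E\|U(0)\|^2_{H^{-d}}\leq Ce^{-c|s|}.
\]
Hence $B_s^\varepsilon(0)$ converges to a limit $B^\varepsilon$, uniformly in $\varepsilon$.

Let $\bar F$ denote either $\E\bigl((B^\varepsilon)^{\otimes n}\bigr)$ with $n\leq c_0/\xi$, or $\E(B^\varepsilon\otimes B^{\varepsilon'})$. It is the limit in distributions, as $t\to\infty$, of the corresponding $F(t)$, and so of $\int_t^{t+1}F$. By \eqref{eq:apriori}, these averages are bounded in $H^1$ for fixed parameters. We integrate \eqref{eq:hopf} over $(t,t+1)$ and pass to the limit. This gives $\bar F\in H^1$ and
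\begin{equation}\label{eq:bar}
\|\bar F\|^2+\cE_{\kappa,\eta}(\bar F)\leq C_n,\qquad\fa_{\kappa,\eta}(\bar F,G)=0\quad\text{for all smooth }G .
\end{equation}

(c) \emph{The limit $\varepsilon\to0$.} By Lemma \ref{le:elliptic} (ii), the functions $\bar F$ are bounded in $\cH_n$. Fix a smooth $G$. By \eqref{eq:bar} and Lemma \ref{le:Q} (i), (ii), the quantity $|\fa(\bar F,G)|=|(\fa-\fa_{\kappa,\eta})(\bar F,G)|$ is at most a constant, depending on $G$ and $n$, times
\[
\sum_i\kappa_i\|\nabla_i\bar F\|+\int_{\{\delta<\eta\}}\bigl(\delta^{\xi-1}|\nabla\bar F|+\delta^{\xi-2}|\bar F|\bigr).
\]
By \eqref{eq:two} and \eqref{eq:bar}, this is at most
\[
C_n\max_i\kappa_i^{1/2}+C_n\Bigl(\int_{\{\delta<\eta\}}\delta^{\xi-2}\Bigr)^{1/2},
\]
which tends to zero with the parameters. Hence every weak limit point $F_*\in\cH_n$ of the $\bar F$ satisfies $\fa(F_*,\cdot)=0$ on $\cH_n$.

Consider the mixed correlations. The difference of two limit points is centered, so it vanishes by Proposition \ref{pr:coercive} (ii). Therefore $\E(B^\varepsilon\otimes B^{\varepsilon'})$ converges weakly in $L^2$ as $\varepsilon,\varepsilon'\to0$, and $\E\langle B^\varepsilon,B^{\varepsilon'}\rangle_{H^{-d}}$ converges as well. This means that $(B^\varepsilon)$ is a Cauchy family in $L^2(\Omega;H^{-d})$. We call its limit $B$. We have proved (i). For $n\leq c_0/\xi$, (i) identifies the limit of $\E\bigl((B^\varepsilon)^{\otimes n}\bigr)$ as $F_n$, which proves (ii).

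(d) \emph{Proof of (iii).} Decompose $F_n$ as in \eqref{eq:split}. By induction on $n$ we may assume $\|G_n'\|_{\cH_n}\leq C_n\xi$. By (ii), $G_n\in\cH_n$ and
\[
\fa(G_n,G_n)=-\int\bigl\langle\Sigma_{Q_0}(B^o)^{\otimes n},G_n\bigr\rangle-\fa(G_n',G_n).
\]
Proposition \ref{pr:coercive} now gives $\|G_n\|_{\cH_n}\leq C_n\xi$.
\end{proof}

\section{Divergence of the high moments}\label{sec:heavy}

In this section we label the coordinates so that $B^o_1\neq0$. We write $\widehat u(e_1)=\int_\T u(x)e^{-ix_1}dx$, where $x_1,x_2,x_3$ now stand for coordinates of a single point. By a \emph{control} we mean a real divergence free vector field $v(t,x)$, piecewise constant in time, which contains only the Fourier modes $|k|=1$.

\subsection{A dynamo made of randomly translated shears}

\begin{lemma}\label{le:dynamo}
There is $M=M(d)$ with the following property. For every integer $J\geq1$ there is a control $v$ on $[0,2J+1]$, with $|v|\leq M$, such that the solution of
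\begin{equation}\label{eq:controlled}
\partial_tu+L_vu=\nu_0\triangle u,\qquad u(0)=B^o,
\end{equation}
satisfies $|\widehat u(2J+1,e_1)|\geq c\,|B_1^o|\,e^{2J}$.
\end{lemma}

\begin{proof}
On $[0,1]$ we take $v=\sin x_1\,e_3$. Then $u=B^o+B_1^o\nu_0^{-1}(1-e^{-\nu_0t})\cos x_1\,e_3$. Thus $\widehat u(1,e_1)=\beta e_3$ with $|\beta|\geq c|B_1^o|$.

Next consider, for $\alpha,\alpha'>0$, the shear
\[
v_+=\alpha\sin x_3\,e_1+\alpha'\cos x_3\,e_2 .
\]
We average the time one solution operator for the field $v_+(\cdot-y)$ over $y\in\T$. The average commutes with translations, so it is a Fourier multiplier. Its symbol $\mathsf M_+$ at the frequency $e_1$ sends $z\in\mathbb C^d$ to $\widehat u(1,e_1)$, where $u$ now solves the equation with the field $v_+$ and the initial value $ze^{ix_1}$.

Let $z=z_2e_2+z_3e_3$. Then $u=e^{ix_1}g(t,x_3)$, and the components of $g$ of index larger than three vanish. Since $u$ remains divergence free, $g_1=i\partial_3g_3$ has mean zero. With $\mathcal L=\nu_0(\partial_3^2-1)-i\alpha\sin x_3$, we have
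\[
\partial_tg_3=\mathcal Lg_3,\qquad\partial_tg_2=\mathcal Lg_2-\alpha'\sin x_3\,g_3 .
\]
Set $\psi=e^{t\mathcal L}1$. Differentiating its equation with respect to $\alpha$, we find
\[
g_3=z_3\psi,\qquad g_2=z_2\psi-i\alpha'z_3\,\partial_\alpha\psi .
\]
Let $\vartheta(\alpha)$ be the mean of $\psi(1,\cdot)$. It is real, because $\overline{\psi(t,x_3)}=\psi(t,-x_3)$. Duhamel's series shows that $\vartheta$ is entire in $\alpha$ and that
\[
\vartheta(\alpha)=e^{-\nu_0}\Bigl(1-\frac{\alpha^2}2\int_0^1\!\!\int_0^te^{-\nu_0(t-s)}ds\,dt+O(\alpha^3)\Bigr),
\]
uniformly for complex $|\alpha|\leq1$ and $1\leq\nu_0\leq C$. We can thus fix $\alpha$ small and then $\alpha'$ large, both depending only on $d$, so that $\vartheta:=\vartheta(\alpha)>0$ and $\tau:=-\alpha'\vartheta'(\alpha)\geq e$.

The same computation applies to $v_-=\alpha\sin x_2\,e_1-\alpha'\cos x_2\,e_3$. Both symbols preserve the span of $e_2,e_3$, and in the basis $(ie_2,e_3)$ they read
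\[
\mathsf M_+=\begin{pmatrix}\vartheta&\tau\\0&\vartheta\end{pmatrix},\qquad
\mathsf M_-=\begin{pmatrix}\vartheta&0\\\tau&\vartheta\end{pmatrix}.
\]
On the $2J$ remaining unit intervals we alternate $v_+$ and $v_-$, with independent uniform translations. The average of $\widehat u(2J+1,e_1)$ over the translations is $\beta(\mathsf M_-\mathsf M_+)^Je_3$. Since the entries of the matrices are nonnegative, this vector has norm at least $|\beta|\tau^{2J}$. Some choice of the translations does at least as well as the average.
\end{proof}

\subsection{The critical order}

\begin{theorem}\label{th:heavy}
There is $C_0=C_0(d)$ such that if $\xi\leq c_0/2$ and $p\geq C_0/\xi$, the field $B$ of Theorem \ref{th:stationary} satisfies $\E|\widehat B(e_1)|^p=\infty$. Consequently,
\[
\frac{c_0}\xi\leq\sup\bigl\{p:\ \E\|B\|^p_{H^{-d}}<\infty\bigr\}\leq\frac{C_0}\xi .
\]
\end{theorem}

\begin{proof}
Let $p\geq2$. Fix $J$, and shift the control of Lemma \ref{le:dynamo} to the interval $[-2J-1,0]$. For small $\eta$, the fields $\sigma_l$ with $|k|=1$ have amplitudes at least $c\,\xi^{1/2}$. Hence $v=\sqrt2\sum_lg_l(t)\sigma_l$, where the $g_l$ are deterministic and $\sum_lg_l^2\leq C/\xi$. Set
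\[
Y_t=\exp\Bigl(\sum_l\int_{-2J-1}^tg_l\,dw^l-\frac12\sum_l\int_{-2J-1}^tg_l^2\,dt'\Bigr).
\]
If $p'=p/(p-1)$, then
\[
\|Y_0\|_{L^{p'}(\Omega)}\leq\exp\Bigl(\frac{C(2J+1)}{\xi(p-1)}\Bigr).
\]
In particular, $\|Y_0\|_{L^2(\Omega)}$ remains bounded as $\eta\to0$.

Let $s\leq-2J-1$. By It\^o's formula, $u^\varepsilon(t)=\E\bigl(Y_tB_s^\varepsilon(t)\bigr)$ solves the equation in \eqref{eq:controlled}, with $\kappa+\nu_\eta$ in place of $\nu_0$. It equals $B^o$ at time $-2J-1$. By H\"older's inequality,
\[
|\widehat{u^\varepsilon}(0,e_1)|\leq\|Y_0\|_{L^{p'}}\|\widehat B(e_1)\|_{L^p}+C\|Y_0\|_{L^2}\|B_s^\varepsilon(0)-B\|_{L^2(\Omega;H^{-d})}.
\]
We let $s\to-\infty$ and $\varepsilon\to0$. The last term tends to zero by Theorem \ref{th:stationary}, and the solution of \eqref{eq:controlled} depends continuously on the diffusivity. Thus
\[
\|\widehat B(e_1)\|_{L^p}\geq c\,|B_1^o|\exp\Bigl(2J-\frac{C(2J+1)}{\xi(p-1)}\Bigr).
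\]
If $\xi(p-1)\geq2C$, the right hand side tends to infinity with $J$.
\end{proof}

\section{Zero modes of the self--similar operator}\label{sec:zero}

From now on $n\geq2$ is fixed. Constants may depend on $n$ and $d$, and $\xi$ is smaller than a constant which depends only on $n$ and $d$. We set
\[
V=\Bigl\{x\in(\R^d)^n:\ \sum_ix_i=0\Bigr\},\qquad N=\dim V=d(n-1)\geq3 .
\]
Let $\Bb_r$ be the ball of radius $r$ in $V$, let $\Bb=\Bb_1$, and let $\Sb$ be the unit sphere, with its normalized measure. We identify a function on $V$ with its extension which is invariant under the translations $(x_i)_i\mapsto(x_i+y)_i$. Then $\sum_i\nabla_iF=0$, so adding a constant matrix to $K$ changes neither \eqref{eq:Gamma} nor \eqref{eq:Sigma}.

\subsection{The rescaled forms}

For $0<r\leq1/2$ set $R_r(y)=r^{-\xi}R(ry)$, and set $R_0=0$. By Lemma \ref{le:Q} (iii), $K_r:=-D+\xi R_r$ equals $r^{-\xi}\bigl(Q_0(r\,\cdot)-\nu_0I\bigr)$ when $r>0$. We define symmetric operators $A_r(x)$ on $V$ and forms $\fb_r$ by
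\[
A_r(x)z\cdot z'=\sum_{i,j}K_r(x_{ij})z_i\cdot z_j',\qquad
\fb_r(F,G)=\int_\Bb\Bigl(\langle A_r\nabla F,\nabla G\rangle+\langle\Sigma_{K_r}F,G\rangle\Bigr).
\]
We write $A=A_0$, which is homogeneous of degree $\xi$. For $O=\Bb$ or $O=\Sb$, let $\cH(O)$ be the completion of $C^\infty(\overline O;E_n)$ for the norm
\[
\|F\|^2_{\cH(O)}=\int_O\bigl(|F|^2+\langle A\nabla F,\nabla F\rangle\bigr).
\]
On $\Sb$, the gradient is the tangential one. We fix $s_0\in\bigl(2N/(N+2),2\bigr)$, so that $W^{1,s_0}(O)$ embeds compactly in $L^2(O)$.

\begin{lemma}\label{le:local} The following hold.
\begin{enumerate}
\item[(i)] On $\overline\Bb$ we have $\delta^\xi I\leq A\leq CI$ and $|A-I|\leq C\xi(1+|\log\delta|)\leq C\xi\delta^{\xi-1}$. Moreover, for $0\leq r\leq1/2$,
\[
|\Sigma_{K_r}F|\leq C\xi\bigl(\delta^{\xi-1}|\nabla F|+\delta^{\xi-2}|F|\bigr).
\]
\item[(ii)] If $O=\Bb$ or $O=\Sb$, and $F\in\cH(O)$, then
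\[
\int_O\delta^{\xi-2}|F|^2\leq C\|F\|^2_{\cH(O)},\qquad\|\nabla F\|^2_{L^{s_0}(O)}\leq C\int_O\langle A\nabla F,\nabla F\rangle .
\]
\item[(iii)] For $x\in\Bb$ and $z,z'\in V$ we have
\[
|(A_r-A)z\cdot z'|\leq Cr^{2-\xi}(Az\cdot z)^{1/2}(Az'\cdot z')^{1/2}.
\]
Consequently,
\[
|(\fb_r-\fb_0)(F,G)|\leq Cr^{2-\xi}\biggl(\Bigl(\int_\Bb\langle A\nabla F,\nabla F\rangle\Bigr)^{1/2}+\xi\|F\|_{\cH(\Bb)}\biggr)\|G\|_{\cH(\Bb)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $z\in V$, \eqref{eq:D1} gives
\begin{equation}\label{eq:A}
Az\cdot z=\xi\int_0^\infty\sum_{i,j}q\Bigl(\frac{x_{ij}}\ell\Bigr)z_i\cdot z_j\,\ell^{\xi-1}d\ell
=c_\xi\int_{\R^d}\Bigl|P_k\sum_jz_je^{ik\cdot x_j}\Bigr|^2\frac{dk}{|k|^{d+\xi}}.
\end{equation}
The lower bound on $A$ follows as in Lemma \ref{le:elliptic}. Since $|z|^2=-\sum_{i\neq j}z_i\cdot z_j$ on $V$, we have $(A-I)z\cdot z=\sum_{i\neq j}(I-D(x_{ij}))z_i\cdot z_j$. The other bounds now follow from \eqref{eq:D2} and from
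\begin{equation}\label{eq:Rr}
\|R_r\|_{C^{2d+2}(\{|y|\leq4\})}\leq Cr^{2-\xi},
\end{equation}
which holds because $R$ is even and $R(0)=0$.

(ii) Each set $\{x_i=x_j\}$ is a subspace of $V$ of codimension $d\geq3$. Hardy's inequality in the normal variables gives $\int_O\delta^{-2}|g|^2\leq C\|g\|^2_{H^1(O)}$. To see this, we extend $g$ to a compactly supported function on $V$; when $O=\Sb$, we use its extension of degree zero times a radial cutoff. We apply the inequality to $g=\delta^{\xi/2}F$ with $F$ smooth, and absorb the term $C\xi^2\int_O\delta^{-2}|g|^2$ as in Lemma \ref{le:hardy}. This gives the first bound. The second one is H\"older's inequality, since $\delta^{-\xi s_0/(2-s_0)}\leq\delta^{-2}$ for small $\xi$. Both bounds extend by density, and the second shows that $\cH(O)$ is a space of functions.

(iii) We claim that if $v$ is a smooth divergence free field on $\{|y|\leq2\}\subset\R^d$, then
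\begin{equation}\label{eq:test}
\Bigl|\sum_iz_i\cdot v(x_i)\Bigr|\leq C\xi^{-1/2}\|v\|_{C^{d+1}}(Az\cdot z)^{1/2}.
\end{equation}
Indeed, $v^a=\partial_b\Psi^{ab}$, where
\[
\Psi^{ab}(y)=\int_0^1t^{d-2}\bigl(v^a(ty)y^b-v^b(ty)y^a\bigr)dt
\]
is antisymmetric. Let $\zeta\in C_c^\infty(\{|y|<2\})$ be equal to one near $\{|y|\leq1\}$. The field $\tilde v^a=\partial_b(\zeta\Psi^{ab})$ is divergence free on $\R^d$, agrees with $v$ at the points $x_i$, and satisfies $\|\tilde v\|_{H^d}\leq C\|v\|_{C^{d+1}}$. Its Fourier transform is orthogonal to $k$. Thus \eqref{eq:test} follows from Fourier inversion, the Cauchy--Schwarz inequality, \eqref{eq:A} and $c_\xi\geq c\,\xi$.

We apply \eqref{eq:test} to $v(y)=\sum_jR_r(y-x_j)z_j'$. For fixed $y$, each component of each derivative of $v$ has the form $\sum_jz_j'\cdot v'(x_j)$ with $v'$ divergence free. A second use of \eqref{eq:test}, together with \eqref{eq:Rr}, gives
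\[
\|v\|_{C^{d+1}}\leq C\xi^{-1/2}r^{2-\xi}(Az'\cdot z')^{1/2}.
\]
Since $(A_r-A)z\cdot z'=\xi\sum_iz_i\cdot v(x_i)$, the first inequality in (iii) follows. For the second one, we note that $|\Sigma_{\xi R_r}F|\leq C\xi r^{2-\xi}(|\nabla F|+|F|)$ and use (i) and (ii).
\end{proof}

By (i) and (ii), the forms $\fb_r$ are continuous on $\cH(\Bb)$, and their stretching parts have norm at most $C\xi$.

\subsection{Homogeneous solutions and their exponents}

We identify a symmetric tensor $T\in\Sym^n\subset E_n$ with the polynomial $y\mapsto\langle T,y^{\otimes n}\rangle$. Then
\[
\Sym^n=\bigoplus_mE_{n,m},\qquad m\in\{n,n-2,\dots\},\quad m\geq0,
\]
where $E_{n,m}$ consists of the polynomials $|y|^{n-m}H(y)$ with $H$ harmonic and homogeneous of degree $m$. These are pairwise inequivalent, absolutely irreducible representations of $O(d)$. Hence they are mutually orthogonal, and an endomorphism of $\Sym^n$ which commutes with $O(d)$ acts on each of them as a real scalar. We write $T_m$ for the component of $T$ in $E_{n,m}$.

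\begin{proposition}\label{pr:zero}
There are real numbers $\gamma_{n,m}$, depending only on $n,m,d,\xi$, and a linear map $T\mapsto Z_T$ from $\Sym^n$ to the symmetric functions on $V$, such that the following hold.
\begin{enumerate}
\item[(i)] The map commutes with $O(d)$. If $T\in E_{n,m}$, then $Z_T$ is homogeneous of degree $\gamma_{n,m}$.
\item[(ii)] We have $Z_T\in\cH(\Bb)$, $\|Z_T-T\|_{\cH(\Bb)}\leq C\xi|T|$, and $\fb_0(Z_T,G)=0$ for all $G\in C_c^\infty(\Bb)$.
\item[(iii)] The numbers $\gamma_{n,m}$ satisfy \eqref{eq:exponents}.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) \emph{Reduction to the sphere.} Write $x=\rho\omega$ with $\omega\in\Sb$. For $|\lambda|\leq1/4$ set $\mu=N-2+\xi+\lambda>0$. Since $N\geq3$, the map $f\mapsto\rho^\lambda f(\omega)$ is bounded from $\cH(\Sb)$ to $\cH(\Bb)$. Given $G\in C_c^\infty(\Bb)$, set $g(\omega)=\int_0^\infty\rho^{\mu-1}G(\rho\omega)d\rho$. Then $\int_0^\infty\rho^\mu\partial_\rho G\,d\rho=-\mu g$. In polar coordinates we therefore find that $\fb_0(\rho^\lambda f,G)$ is a fixed positive multiple of
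\[
\fp_\lambda(f,g):=\int_\Sb\Bigl(\bigl\langle A(\nabla f+\lambda\omega f),\nabla g-\mu\omega g\bigr\rangle-\bigl\langle\Sigma_D(\rho^\lambda f),g\bigr\rangle\Bigr).
\]
It is enough to solve $\fp_\lambda(f,\cdot)=0$ on $\cH(\Sb)$. As $\omega$ is orthogonal to tangential gradients,
\begin{equation}\label{eq:pencil}
\fp_\lambda(f,g)=\int_\Sb\langle A\nabla f,\nabla g\rangle-\lambda\mu\int_\Sb\langle f,g\rangle+\fr_\lambda(f,g),
\end{equation}
where
\begin{align*}
\fr_\lambda(f,g)=\int_\Sb\Bigl(&\lambda\langle(A-I)\omega f,\nabla g\rangle-\mu\langle(A-I)\nabla f,\omega g\rangle\\
&-\lambda\mu\langle(A-I)\omega f,\omega g\rangle-\langle\Sigma_D(\rho^\lambda f),g\rangle\Bigr).
\end{align*}
By Lemma \ref{le:local} (i) and (ii), $\fr_\lambda$ is a polynomial in $\lambda$ whose coefficients are bilinear forms on $\cH(\Sb)$ of norm at most $C\xi$.

(b) \emph{Reduction to finite dimension.} Let $\cH^0\subset\cH(\Sb)$ be the subspace of functions of mean zero. By Lemma \ref{le:local} (ii) and the Sobolev--Poincar\'e inequality, $\int_\Sb\langle A\nabla f,\nabla f\rangle\geq c\|f\|^2_{\cH(\Sb)}$ on $\cH^0$. Hence there is $\lambda_0\in(0,1/4)$ such that $\fp_\lambda$ is uniformly coercive on $\cH^0$ for $|\lambda|\leq\lambda_0$ and small $\xi$. By the Lax--Milgram lemma, for each constant $T\in E_n$ there is a unique $f_{\lambda,T}\in\cH^0$ such that
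\[
\fp_\lambda(T+f_{\lambda,T},g)=0\qquad\text{for all }g\in\cH^0 .
\]
It depends smoothly on $\lambda$. Since $\fp_\lambda(T,g)=\fr_\lambda(T,g)$ for $g\in\cH^0$, we have
\begin{equation}\label{eq:corrector}
\|f_{\lambda,T}\|_{\cH(\Sb)}+\|\partial_\lambda f_{\lambda,T}\|_{\cH(\Sb)}\leq C\xi|T| .
\end{equation}
Define an endomorphism $\Lambda(\lambda)$ of $E_n$ by
\[
\langle\Lambda(\lambda)T,T'\rangle=\fp_\lambda(T+f_{\lambda,T},T')=-\lambda\mu\langle T,T'\rangle+\fr_\lambda(T+f_{\lambda,T},T').
\]
If $\Lambda(\lambda)T=0$, then $\fp_\lambda(T+f_{\lambda,T},\cdot)$ vanishes on all of $\cH(\Sb)$. We have $\fr_0(T,T')=-\langle UT,T'\rangle$, where
\[
U=\sum_{i\neq j}\Bigl(\int_\Sb\partial_{a'}\partial_{b'}D^{ab}(x_{ij})\Bigr)S_i^{aa'}S_j^{bb'} .
\]
Thus \eqref{eq:corrector} gives
\begin{equation}\label{eq:Lambda}
\Lambda(\lambda)=-(N-2)\lambda-U+O(\lambda^2+\xi^2),\qquad\Lambda'(\lambda)=-(N-2+2\lambda)+O(\xi).
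\end{equation}

The form $\fp_\lambda$ is invariant under $O(d)$ and under permutations, when they act on the points and on the tensor factors together. By uniqueness, $T\mapsto f_{\lambda,T}$ and $\Lambda(\lambda)$ commute with both actions. So does $U$. Hence $\Lambda(\lambda)$ and $U$ preserve $\Sym^n$ and act on $E_{n,m}$ as scalars $\Lambda_m(\lambda)$ and $U_m=O(\xi)$. By \eqref{eq:Lambda}, $\Lambda_m$ is strictly decreasing on $[-\lambda_0,\lambda_0]$ and has exactly one zero $\gamma_{n,m}$ there, with
\begin{equation}\label{eq:gammaU}
\gamma_{n,m}=-\frac{U_m}{N-2}+O(\xi^2).
\end{equation}
The choice of $\varphi$ enters $\fp_\lambda$ only through the overall factor $\beta_\xi$, so it does not affect $\gamma_{n,m}$. We set
\[
Z_T=\sum_m\rho^{\gamma_{n,m}}\bigl(T_m+f_{\gamma_{n,m},T_m}(\omega)\bigr).
\]
Then (i) holds. So does (ii), by (a), \eqref{eq:corrector} and the bound $\|\rho^\lambda-1\|_{H^1(\Bb)}\leq C|\lambda|$.

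(c) \emph{Computation of $U$.} On $\Sb$, the vector $x_{ij}/\sqrt2$ is the orthogonal projection of $x$ onto a subspace of dimension $d$. Its direction is uniform and independent of its length. A standard Gaussian vector $X$ in $\R^l$, $l\geq3$, satisfies $\E|X|^{-2}=1/(l-2)$. Comparing $l=d$ with $l=N$, we obtain
\begin{equation}\label{eq:radial}
\int_\Sb|x_{ij}|^{\xi-2}=\frac{N-2}{2(d-2)}+O(\xi).
\end{equation}
The average of $\partial_{a'}\partial_{b'}D^{ab}$ over the unit sphere of $\R^d$ is an isotropic tensor, symmetric in $(a,b)$ and in $(a',b')$. Its contraction in $(a,a')$ vanishes. It is therefore of the form
\[
\varsigma\bigl((d+1)I^{ab}I^{a'b'}-I^{aa'}I^{bb'}-I^{ab'}I^{ba'}\bigr).
\]
We contract in $(a,b)$ and in $(a',b')$, and use ${\rm Tr}\,D=\beta_\xi(d+\xi)|x|^\xi$. This gives
\[
\varsigma\,d(d-1)(d+2)=\beta_\xi(d+\xi)\,\xi\,(d-2+\xi),\qquad\varsigma=\frac{(d-2)\,\xi}{(d-1)(d+2)}+O(\xi^2).
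\]
The operator $S_i^{aa}S_j^{bb}$ is the identity, and $S_i^{ab}S_j^{ba}$ exchanges two factors. On $\Sym^n$, the operator $\sum_{i\neq j}S_i^{ab}S_j^{ab}$ corresponds to $|y|^2\triangle_y$. Its eigenvalue on $E_{n,m}$ is $n(n+d-2)-m(m+d-2)$. Together with \eqref{eq:radial}, this yields
\[
\frac{U_m}{N-2}=\frac{(d+1)\bigl(n(n+d-2)-m(m+d-2)\bigr)-2n(n-1)}{2(d-1)(d+2)}\,\xi+O(\xi^2).
\]
Since $(d+1)n(n+d-2)-2n(n-1)=(d-1)n(n+d)$, \eqref{eq:gammaU} is \eqref{eq:exponents}.
\end{proof}

For $r>0$ we write $r^\gamma T=\sum_mr^{\gamma_{n,m}}T_m$. Then
\begin{equation}\label{eq:dilate}
Z_T(r\,\cdot)=Z_{r^\gamma T},\qquad\text{and}\qquad|r^{\pm\gamma}T|\leq r^{-C\xi}|T|\quad\text{if } r\leq1 .
\end{equation}

\section{Short distance expansion of the correlation functions}

We keep the notation of Section \ref{sec:zero}, and set
\[
\|u\|_r=\Bigl(\frac1{|\Bb_r|}\int_{\Bb_r}|u|^2\Bigr)^{1/2}.
\]
By Lemma \ref{le:local} (iii), there is $r_*\in(0,1/2)$, independent of $\xi$, such that $A/2\leq A_r\leq2A$ on $\Bb$ for $r\leq r_*$.

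The function $F_n$ of Theorem \ref{th:stationary} is symmetric and invariant under simultaneous translations of the points. The map $(y,x)\mapsto(y+x_i)_i$ is a diffeomorphism, with constant Jacobian, from $\T\times\Bb_{1/2}$ onto an open subset of $\T^n$. We can thus view $F_n$ as a function on $\Bb_{1/2}$. Averaging smooth approximations over translations, we see that $F_n$ is a limit in $\cH_n$ of smooth invariant functions. Hence, by Theorem \ref{th:stationary} (ii) and a change of scale,
\begin{equation}\label{eq:localeq}
F_n(r\,\cdot)\in\cH(\Bb),\qquad\fb_r\bigl(F_n(r\,\cdot),G\bigr)=0\qquad\text{for } 0<r\leq r_*,\quad G\in C_c^\infty(\Bb).
\end{equation}

\subsection{Approximation by zero modes}

\begin{lemma}\label{le:step}
There are $\theta\in(0,1/2)$ and $\epsilon\in(0,r_*)$, depending only on $n$ and $d$, with the following property. Suppose that $\xi,r\leq\epsilon$, that $u\in\cH(\Bb)$ is symmetric, that $\|u\|_1\leq1$, and that
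\[
|\fb_r(u,G)|\leq\epsilon\|G\|_{\cH(\Bb)}\qquad\text{for all }G\in C_c^\infty(\Bb).
\]
Then there is $T\in\Sym^n$ such that $|T|\leq1$ and $\|u-Z_T\|_\theta\leq\theta^{3/4}$.
\end{lemma}

\begin{proof}
A harmonic function with $\|u\|_1\leq1$ satisfies $|u(0)|\leq1$ and $\|u-u(0)\|_\theta\leq C\theta$ for $\theta<1/2$. We fix $\theta$ so that $C\theta\leq\theta^{3/4}/2$. Suppose that no $\epsilon$ works. We then obtain counterexamples $u_l$ with $\xi_l,r_l\leq\epsilon_l\to0$.

Let $\zeta\in C_c^\infty(\Bb)$ be real valued, and set $X_l=\int\zeta^2\langle A\nabla u_l,\nabla u_l\rangle$. Then
\[
\|\zeta u_l\|^2_{\cH(\Bb)}+\|\zeta^2u_l\|^2_{\cH(\Bb)}\leq C_\zeta(X_l+1).
\]
By density we may test with $G=\zeta^2u_l$. Since $A/2\leq A_{r_l}\leq2A$, the principal part of $\fb_{r_l}(u_l,\zeta^2u_l)$ is at least $X_l/4-C_\zeta$. By Lemma \ref{le:local} (i), and by (ii) applied to $\zeta u_l$, the stretching part is at most $C_\zeta\xi_l(X_l+1)$ in absolute value. Therefore
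\[
X_l/4\leq C_\zeta+C_\zeta(\xi_l+\epsilon_l)(X_l+1),
\]
and $(X_l)_l$ is bounded. By Lemma \ref{le:local} (ii), $(u_l)_l$ is bounded in $W^{1,s_0}_{\rm loc}(\Bb)$. A subsequence converges, weakly in this space and strongly in $L^2_{\rm loc}(\Bb)$, to a symmetric function $u$ with $\|u\|_1\leq1$.

Let $G\in C_c^\infty(\Bb)$, and choose $\zeta=1$ near its support. The stretching part of $\fb_{r_l}(u_l,G)=\fb_{r_l}(\zeta u_l,G)$ is $O(\xi_l)$. By Lemma \ref{le:local} (i) and (iii), $A_{r_l}\to I$ in $L^p(\Bb)$ for every finite $p$. Hence $\int\langle\nabla u,\nabla G\rangle=0$, and $u$ is harmonic. The tensor $T=u(0)$ is symmetric and $|T|\leq1$. By Proposition \ref{pr:zero} (ii), the zero modes $Z_T$ built with $\xi=\xi_l$ tend to $T$ in $L^2(\Bb)$. Thus $\|u_l-Z_T\|_\theta\to\|u-u(0)\|_\theta\leq\theta^{3/4}/2$, which is a contradiction.
\end{proof}

\begin{theorem}\label{th:expansion}
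For every $d\geq3$ and $n\geq2$ there are $\xi_0,C>0$ such that the following holds for $0<\xi\leq\xi_0$. There is $T\in\Sym^n$ such that
\[
|T-(B^o)^{\otimes n}|\leq C\xi,\qquad\|F_n-Z_T\|_r\leq C\xi\,r^{1/2}\quad\text{for }0<r\leq1/2 .
\]
Moreover, none of the components $T_m$ vanishes.
\end{theorem}

\begin{proof}
Let $\theta,\epsilon$ be as in Lemma \ref{le:step}, and set $r_l=\epsilon\theta^l$. We choose a large constant $M$ below, and then $\xi_0$ small in terms of $M$. We construct tensors $T^l\in\Sym^n$ such that $T^0=(B^o)^{\otimes n}$ and
\begin{equation}\label{eq:iteration}
\|F_n-Z_{T^l}\|_{r_l}\leq M\xi\,\theta^{3l/4},\qquad|T^{l+1}-T^l|\leq2M\xi\,\theta^{5l/8}.
\end{equation}
For small $\xi$, the second bound keeps $|T^l|\leq2$.

For $l=0$ and large $M$, the first bound follows from Theorem \ref{th:stationary} (iii) and Proposition \ref{pr:zero} (ii). Suppose $T^0,\dots,T^l$ have been constructed, and set
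\[
u=\frac{(F_n-Z_{T^l})(r_l\,\cdot)}{M\xi\,\theta^{3l/4}},\qquad Z=Z_{r_l^\gamma T^l}.
\]
Then $u$ is symmetric and $\|u\|_1\leq1$. By \eqref{eq:localeq} and Proposition \ref{pr:zero} (ii),
\[
M\xi\,\theta^{3l/4}\,\fb_{r_l}(u,G)=-(\fb_{r_l}-\fb_0)(Z,G)\qquad\text{for }G\in C_c^\infty(\Bb).
\]
The same proposition and \eqref{eq:dilate} give
\[
\Bigl(\int_\Bb\langle A\nabla Z,\nabla Z\rangle\Bigr)^{1/2}+\xi\|Z\|_{\cH(\Bb)}\leq C\xi\,r_l^{-C\xi}.
\]
Hence, by Lemma \ref{le:local} (iii),
\[
|\fb_{r_l}(u,G)|\leq\frac{C\,r_l^{2-C\xi}}{M\theta^{3l/4}}\|G\|_{\cH(\Bb)}\leq\frac CM\|G\|_{\cH(\Bb)} .
\]
We fix $M$ so that $C/M\leq\epsilon$. Lemma \ref{le:step} provides $T'$ with $|T'|\leq1$ and $\|u-Z_{T'}\|_\theta\leq\theta^{3/4}$. We set
\[
T^{l+1}=T^l+M\xi\,\theta^{3l/4}\,r_l^{-\gamma}T' .
\]
This gives the first bound in \eqref{eq:iteration} at rank $l+1$. The second one holds at rank $l$, because $r_l^{-C\xi}\leq2\theta^{-l/8}$ for small $\xi$.

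The sequence $(T^l)_l$ converges to a tensor $T$ with $|T-T^l|\leq C\xi\,\theta^{5l/8}$. Using \eqref{eq:dilate} again, we obtain
\[
\|F_n-Z_T\|_{r_l}\leq M\xi\,\theta^{3l/4}+Cr_l^{-C\xi}|T-T^l|\leq C\xi\,\theta^{l/2}.
\]
This proves the estimate for $r\leq\epsilon$. For $\epsilon\leq r\leq1/2$ it follows as in the case $l=0$.

By polarization, the $O(d)$--orbit of $(B^o)^{\otimes n}$ spans $\Sym^n$. Hence each component of $(B^o)^{\otimes n}$ is nonzero, and its norm depends only on $n,m,d$. Thus $T_m\neq0$ for small $\xi$.
\end{proof}

\subsection{Scaling of the coarse grained field}

Let $\phi\in C_c^\infty(\R^d)$ be radial, with $\int\phi=1$. We view $B$ as a periodic distribution on $\R^d$ and set $B_r=\int_{\R^d}B(ry)\phi(y)dy$. By translation invariance, the choice of the center does not matter.

\begin{theorem}[anomalous scaling]\label{th:scaling}
Let $d\geq3$, $n\geq2$ and $0<\xi\leq\xi_0(n,d)$. Let $H$ be a homogeneous harmonic polynomial of degree $m\leq n$, with $n-m$ even. Then, as $r\to0$,
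\[
\E\Bigl(|B_r|^{n-m}H(B_r)\Bigr)=a\,r^{\gamma_{n,m}}+O(r^{1/2}),\qquad|a-H(B^o)|\leq C\xi,
\]
where $C$ depends only on $n,d,\phi,H$. The exponent $\gamma_{n,m}$ is the one of Proposition \ref{pr:zero}, and it satisfies \eqref{eq:exponents}.
\end{theorem}

\begin{proof}
Let $\Phi\in C_c^\infty(V)$ be the density of the image of $\phi(y_1)\cdots\phi(y_n)\,dy$ under the orthogonal projection onto $V$. It has integral one, and it is invariant under $O(d)$ and under permutations. By Theorem \ref{th:expansion}, for small $r$,
\[
\E(B_r^{\otimes n})=\int_VF_n(rx)\Phi(x)dx=\sum_{m'}r^{\gamma_{n,m'}}\int_VZ_{T_{m'}}\Phi+O(r^{1/2}).
\]
The map $T'\mapsto\int_VZ_{T'}\Phi$ sends $\Sym^n$ into itself and commutes with $O(d)$. It therefore acts on each $E_{n,m'}$ as a scalar. By Proposition \ref{pr:zero}, this scalar is $1+O(\xi)$. Let $T_H\in E_{n,m}$ be the tensor of the polynomial $|y|^{n-m}H(y)$. We take the inner product with $T_H$, which selects the term $m'=m$. Finally,
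\[
\langle T,T_H\rangle=\langle(B^o)^{\otimes n},T_H\rangle+O(\xi)=H(B^o)+O(\xi).\qedhere
\]
\end{proof}

\begin{remark}\label{re:skewness} Fix $\phi$ and $n$, and let $\xi$ be small enough.
\begin{enumerate}
\item[(i)] {\bf (intermittency)} If $n\geq4$ is even, then $\E|B_r|^n/(\E|B_r|^2)^{n/2}$ is asymptotic to a positive multiple of the power of $r$ with exponent
\[
\gamma_{n,0}-\frac n2\gamma_{2,0}=-\frac{n(n-2)}{2(d+2)}\,\xi+O(\xi^2)<0 .
\]
\item[(ii)] {\bf (persistent anisotropy)} If $n\geq3$ is odd, the same is true of the ratio $\E\bigl(|B_r|^{n-1}B_r\cdot B^o\bigr)/(\E|B_r|^2)^{n/2}$, with the exponent
\[
\gamma_{n,1}-\frac n2\gamma_{2,0}=\frac{d+2-(n-1)^2}{2(d+2)}\,\xi+O(\xi^2).
\]
When $d=3$, the leading term is $\xi/10$ for $n=3$ and $-11\xi/10$ for $n=5$. Thus the skewness decays slowly at small scales while the hyperskewness diverges, as predicted in \cite{AntonovLM}.
\item[(iii)] The threshold $\xi_0(n,d)$ must tend to zero as $n\to\infty$. Indeed, for small $r$, Jensen's inequality and translation invariance give $\E|B_r|^p\geq2^{-p}\,\E|\widehat B(e_1)|^p$. By Theorem \ref{th:heavy}, this is infinite when $p\geq C_0/\xi$.
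\end{enumerate}
\end{remark}

\end{document}
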